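\documentclass{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\renewcommand{\setminus}{\smallsetminus}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{theorem}[thm]{Theorem}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}

\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\defn}[1]{\emph{#1}}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\setp}[2]{\left\{#1 : #2\right\}}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\pa}{pa}

\newcommand{\thmref}[1]{Theorem~\ref{#1}}
\newcommand{\corref}[1]{Corollary~\ref{#1}}
\newcommand{\lemref}[1]{Lemma~\ref{#1}}

\title{Spaces with homological area comparison are CAT(0)}
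\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fix $\kappa \le 0$.
We show that a complete geodesic space is CAT($\kappa$) if and only if every geodesic triangle bounds a $2$-chain whose area is at most that of the comparison triangle.
The chain may have any genus, and integer, real, or mod $2$ coefficients.
In fact, it is enough to measure the planar images of the triangle under pairs of $1$-Lipschitz functions.
\end{abstract}

\maketitle

The CAT($\kappa$) condition is a statement about geodesics, and in many constructions the geodesics are hard to find.  Areas are often easier to estimate.  Alexandrov \cite{alexandrov} and Reshetnyak \cite{reshetnyak} showed that a triangle in a CAT($\kappa$) space bounds a disk no larger than its comparison triangle.  Lytchak and Wenger \cite{lw18} proved a strong converse: a proper geodesic space is CAT(0) if every loop of length $\ell$ bounds a \emph{disk} of area at most $\ell^2/4\pi$.  Stadler and Wenger \cite{sw} removed the properness assumption.

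The restriction to disks matters in practice.  Ricks \cite{ricks} proved that a closed, rectifiably-connected subset of a locally-finite CAT($\kappa$) $2$-complex is intrinsically CAT($\kappa$) if its first homology vanishes; see \cite{ls} for general two-dimensional spaces.  He points to \cite{lw18} as a possible alternative approach, and to an obstacle: the hypothesis provides chains rather than disks, and the interior of a simple closed curve in his setting can be a punctured torus.  The proofs in \cite{lw18,sw} uniformize a minimal disk, and do not apply to such fillings.  This raises the question of whether the areas of chains can detect an upper curvature bound at all.  We show that they can.

\begin{thmA}[\thmref{main_theorem}]
\label{main thmA}
Let $\kappa \le 0$.  For a geodesic triangle $\Delta$, let $|\overline\Delta|$ be the area of its comparison triangle in $M_\kappa^2$.  For a complete geodesic space $X$, the following are equivalent.
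\begin{enumerate}
\item $X$ is {\rm CAT($\kappa$)}.
\item Every geodesic triangle $\Delta$ in $X$ bounds a Lipschitz $2$-chain of area at most $|\overline\Delta|$.
\item For every geodesic triangle $\Delta$ in $X$ and all $1$-Lipschitz $f,g \colon X \to \R$, the set of points about which the plane curve $(f,g) \circ \Delta$ winds an odd number of times has measure at most $|\overline\Delta|$.
\end{enumerate}
In {\rm (2)} one may use coefficients in $\Z$, $\R$, or $\Z/2$, and either Hausdorff area or mass.
\end{thmA}

When $\kappa = 0$, the number $|\overline\Delta|$ is given by Heron's formula.  Condition (3) involves no surface in $X$; by Lipschitz extension, it depends only on the distances between points of $\Delta$.  The proof uses neither local compactness nor minimal surfaces.  It also shows that the sharp cone inequality characterizes CAT($\kappa$) spaces, and it gives a criterion for all asymptotic cones of a space to be CAT(0) (\corref{asymptotic}).

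We remark that Theorem~\ref{main thmA} asks less of the fillings than \cite{lw18} does, but more of their areas.  One would like to assume only that each loop bounds a chain of area at most $\ell^2/4\pi$.  We fall short of proving this in general, and in particular we do not obtain a new proof of the theorem of Ricks.  We do prove it for spaces with a conical bicombing, a class that contains all Busemann spaces and all injective spaces.

\begin{thmA}[\thmref{bicombing_theorem}]
\label{main thmB}
Let $X$ be a complete metric space with a conical bicombing.  If every Lipschitz loop of length $\ell$ bounds a Lipschitz $2$-chain of mass at most $\ell^2/4\pi$, then $X$ is {\rm CAT(0)}.
\end{thmA}

Earlier conditions under which a Busemann space is CAT(0) include the Ptolemy inequality \cite{fls} and having CAT(0) tangent cones \cite{kell}.

Here is the plan.  We first compare areas in a strip between two geodesics, and deduce that geodesics depend on their endpoints in a Lipschitz way (\thmref{strip_theorem}).  The geodesics from a point to a segment then sweep out a Lipschitz surface, whose tangent planes turn out to be Euclidean (\corref{et}).  A second use of the strip bounds the infinitesimal width of this surface (\lemref{width_lemma}), and a first variation of the segment finishes the proof.

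Several tools are borrowed.  Bounding area from below by two distance functions goes back to Besicovitch; see Gromov \cite{gromov}.  Passing a filling inequality to normed tangent planes follows Wenger \cite{wenger08} and \cite{lw18,sw}.  Ruled surfaces and their developments come from Alexandrov \cite{alexandrov}.

\section{Preliminaries}

Fix $\kappa = -k^2 \le 0$, and let $M_\kappa^2$ be the model plane of curvature $\kappa$.  Put
\[\sn(r) = \frac{\sinh kr}{k}, \qquad \tau(r) = \frac{1}{\sn(r)} \int_0^r \sn = \frac{\tanh (kr/2)}{k},\]
with $\sn(r) = r$ and $\tau(r) = r/2$ if $k = 0$.  The function $\tau$ is increasing, $\tau(r) \le r/2$, and $\tau(r) = r/2 - k^2r^3/24 + O(r^5)$.  We will twice use the following maximum principle: if $h$ is continuous on a compact interval, $h'' \ge k^2 h$ as distributions, and $h \le 0$ at the endpoints, then $h \le 0$.  (Indeed, $h$ is convex on each component of $\set{h > 0}$.)

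From now on $X$ is a geodesic metric space.  Geodesics are shortest paths, parametrized by arc length unless stated otherwise.  Triangles and polygons have geodesic sides, and may be degenerate.  Lebesgue measure in $\R^2$ is written $|\cdot|$.  Our reference for CAT($\kappa$) spaces is \cite{bridson}.

\begin{definition}
The \defn{interior} $\Int c$ of a rectifiable loop $c$ in $\R^2$ is the set of points off $c$ about which $c$ has odd winding number.  A \defn{projection} of $X$ is a map $\Phi = (f,g) \colon X \to \R^2$ with $f$ and $g$ both $1$-Lipschitz.  The \defn{projected area} of a rectifiable loop $c$ in $X$ is
\[\pa(c) = \sup \setp{|\Int (\Phi \circ c)|}{\Phi \text{ is a projection of } X}.\]
\end{definition}

Winding numbers add, and rectifiable plane curves are null sets.  Hence $\pa$ is subadditive when a polygon is cut along a diagonal.

Let $u$ be a Lipschitz map from an open subset of $\R^2$ to $X$.  By Kirchheim's theorem \cite{kirchheim}, for almost every $z$ there is a seminorm $N_z$, the \defn{metric differential}, such that
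\[d(u(z+v), u(z+w)) = N_z(v-w) + o(|v|+|w|).\]
For a seminorm $N$ on $\R^2$ with unit ball $B$, let
\[J(N) = \pi / |B|, \qquad J^*(N) = \max \setp{\det(\xi,\eta)}{\xi, \eta \text{ linear},\ |\xi| \le N,\ |\eta| \le N}.\]
The \defn{Hausdorff area} of $u$ is $\int J(N_z)\,dz$, and its \defn{mass} is $\int J^*(N_z)\,dz$.  For a Lipschitz singular chain $\sum a_i u_i$ one adds the areas of the $u_i$ with weights $|a_i|$.  Reversing or subdividing a geodesic changes it by the boundary of a chain of area zero, so we ignore these operations.

\begin{definition}
We say $X$ has \defn{property (ET)} if, for every such $u$, almost every $N_z^2$ is a quadratic form.
\end{definition}

This is the Lipschitz version of the property introduced in \cite[Section 11]{lw17}.  In a space with (ET), Hausdorff area and mass agree.

\begin{lemma}\label{mass_lemma}
If a Lipschitz loop $c$ bounds a Lipschitz chain $S$ with coefficients in $\Z$, $\R$, or $\Z/2$, then $\pa(c)$ is at most the mass of $S$.
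\end{lemma}
\begin{proof}
Write $S = \sum a_i u_i$ and let $\Phi$ be a projection.  For almost every $z \in \R^2$, the winding number of $\Phi \circ c$ about $z$ equals, in the coefficient ring, the sum of the signed numbers of preimages of $z$ under the maps $\Phi \circ u_i$, weighted by the $a_i$.  So $\sum |a_i| \, \#(\Phi \circ u_i)^{-1}(z) \ge 1$ for almost every $z \in \Int (\Phi \circ c)$.  Integrate, and note that the Jacobian of $\Phi \circ u_i$ is bounded by $J^*$ of the metric differential of $u_i$.
\end{proof}

\begin{rem}
The same holds if $c$ bounds a normal current $T$ in the sense of Ambrosio and Kirchheim \cite{ak}, since $\Phi_\# T$ is then given by the winding number and $|T(h,f,g)| \le \int |h| \, d\|T\|$.  So Theorems \ref{main thmA} and \ref{main thmB} also hold for fillings by integral or normal currents.
\end{rem}

We will use only the following weak form of area comparison.

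\begin{definition}
We say $X$ satisfies the \defn{wedge inequality} if
\begin{equation}\label{wedge}\tag{W}
\pa(\Delta) \le \tau(a+b) \sqrt{b^2 - (a-c)^2}
\end{equation}
for every triangle $\Delta$ whose side lengths, in any order, are $a,b,c$.  The vertex opposite the side $b$ is the \defn{apex}.  We say $X$ satisfies the \defn{sharp cone inequality} if
\[\pa(\alpha) \le \int_0^1 \tau(r) \sqrt{|\alpha'|^2 - (r')^2} \, dt, \qquad r(t) = d(p, \alpha(t)),\]
for every $p \in X$ and every Lipschitz loop $\alpha \colon [0,1] \to X$.
\end{definition}

The last integral is the area of the model cone over $\alpha$.  For cone inequalities in CAT($\kappa$) spaces, see \cite{wenger06}.

\begin{lemma}\label{wedge_lemma}
The area $|\overline\Delta|$ is at most the right side of \eqref{wedge}.  Moreover, the wedge inequality is equivalent to the sharp cone inequality.
\end{lemma}
\begin{proof}
For a triangle in $X$ or in $M_\kappa^2$, let $R \colon [0,b] \to \R$ be the distance from the apex along the opposite side.  Since $R \le a+b$, Jensen's inequality gives
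\[\int_0^b \tau(R) \sqrt{1 - (R')^2} \le \tau(a+b) \sqrt{b^2 - (a-c)^2}.\]
In $M_\kappa^2$ the left side is the area of the triangle, in polar coordinates.  In $X$ it is the right side of the cone inequality at the apex, since the two sides through the apex contribute nothing.  This proves the first claim, and that the cone inequality implies \eqref{wedge}.

Now assume \eqref{wedge}, and let $P_n$ be a polygon with vertices $\alpha(i/n)$.  Then $P_n \to \alpha$ uniformly, so $\pa(\alpha) \le \liminf \pa(P_n)$ by Fatou's lemma.  Cut $P_n$ into triangles with apex $p$ and apply \eqref{wedge} to each.  The difference quotients of $\alpha$ and $r$ over the intervals $[i/n, (i+1)/n]$ are bounded, and converge almost everywhere to $|\alpha'|$ and $r'$.  So the resulting sums converge to the required integral.
\end{proof}

The term $(a-c)^2$ in \eqref{wedge} cannot be dropped, as the next example shows.

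\begin{example}
A \defn{Radon norm} on $\R^2$ is one that can be scaled so that $N(x) = \max \setp{|x \wedge y|}{N(y) \le 1}$.  There are strictly convex Radon norms that are not Euclidean \cite{ms}.  For such a norm $J^*(N) = 1$, and every triangle spanned by vectors $x$ and $y$ has mass $|x \wedge y|/2 \le N(x) N(y)/2$.  So $(\R^2, N)$ satisfies $\pa(\Delta) \le ab/2$ for all triangles, but is not CAT(0).
\end{example}

\section{The Strip Theorem}

In this section we assume that $X$ satisfies the wedge inequality.  The following estimate is our main tool.

\begin{lemma}\label{strip_lemma}
Let $\sigma$ and $\alpha \colon [s,t] \to X$ be geodesic segments, and let $\varphi(r) = d(\alpha(r), \sigma)$.  Choose $x,y \in \sigma$, and put
\[w = d(\alpha(s), x), \qquad w' = d(\alpha(t), y), \qquad e = d(x, \alpha(t)) - d(x,y).\]
Then
\[\int_s^t \varphi \le \tau(t-s+w) \, w + \tau(t-s+w+w') \sqrt{w'^2 - e^2} + \tfrac32 (w^2 + w'^2).\]
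\end{lemma}
\begin{proof}
Let $Q$ be the quadrilateral formed by $\alpha$, a geodesic $[\alpha(t), y]$, the arc of $\sigma$ from $y$ to $x$, and a geodesic $[x, \alpha(s)]$.  Cut $Q$ along a diagonal $[x, \alpha(t)]$.  Apply \eqref{wedge} with apex $\alpha(t)$ to the triangle containing $\alpha(s)$, and with apex $x$ to the triangle containing $y$.  Since $d(x, \alpha(t)) \le t-s+w$, this bounds $\pa(Q)$ by the first two terms on the right.

For a lower bound, take the projection $\Phi = (s + d(\alpha(s), \cdot), \ d(\sigma, \cdot))$.  It sends $\alpha$ to the graph of $\varphi$, and $\sigma$ into the horizontal axis.  It sends the other two sides of $Q$ outside the open slab $(s+w, t-w') \times \R$.  So in the upper half of this slab, $\Phi \circ Q$ consists of the graph of $\varphi$ alone, traversed once, and all points below the graph lie in $\Int (\Phi \circ Q)$.  Now $\varphi$ is $1$-Lipschitz, $\varphi(s) \le w$, and $\varphi(t) \le w'$.  Hence the parts of $[s,t]$ outside $(s+w, t-w')$ contribute at most $\frac32 (w^2 + w'^2)$ to the integral of $\varphi$.  Therefore $\pa(Q) \ge \int_s^t \varphi - \frac32 (w^2 + w'^2)$.
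\end{proof}

\begin{theorem}[``The Strip Theorem'']\label{strip_theorem}
If both endpoints of a geodesic $\alpha$ lie within distance $\lambda$ of a geodesic $\sigma$, then all of $\alpha$ lies within distance $4\lambda$ of $\sigma$.  In particular, $X$ is uniquely geodesic.
\end{theorem}
\begin{proof}
Let $h$ be the maximum of $\varphi(r) = d(\alpha(r), \sigma)$; we may assume $h > \lambda$.  Let $(s,t)$ be a component of $\set{\varphi > \lambda}$ on which the maximum is attained, so $\varphi(s) = \varphi(t) = \lambda$.  Apply \lemref{strip_lemma} with $x$ and $y$ the points of $\sigma$ nearest to $\alpha(s)$ and $\alpha(t)$.  Since $\tau(r) \le r/2$, we get
\[\int_s^t (\varphi - \lambda) \le \tfrac92 \lambda^2.\]
The left side is at least $(h-\lambda)^2$ because $\varphi$ is $1$-Lipschitz.  So $h \le (1 + 3/\sqrt2) \lambda \le 4\lambda$.  Uniqueness is the case $\lambda = 0$.
\end{proof}

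\section{Detecting Euclidean planes}

Our next aim is property (ET).  We show that area inequalities pass to limits, and then examine normed planes.  Write $\ell^\infty_m$ for $\R^m$ with the maximum norm.

\begin{definition}
A polygon $P$ in a metric space is a \defn{limit} of geodesic spaces $X_n$ if for every finite set $V \subset P$ there are, along some subsequence, maps $j_n \colon V \to X_n$ with $d(j_n v, j_n v') \to d(v,v')$ for all $v,v' \in V$.
\end{definition}

Suppose a Lipschitz map $u$ into $X$ has a norm $N$ as its metric differential at $z$.  Then every straight-sided polygon in $(\R^2, N)$ is a limit of the rescaled spaces $(X, nd)$, by way of $j_n(v) = u(z + v/n)$.

\begin{lemma}\label{transfer_lemma}
Let $P$ be a limit of the spaces $X_n$, let $\Phi \colon P \to \ell^\infty_m$ be $1$-Lipschitz, and let $\delta > 0$.  Along a subsequence, there are polygons $P_n$ in $X_n$ and $1$-Lipschitz maps $\Phi_n \colon X_n \to \ell^\infty_m$ such that:
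\begin{enumerate}
\item the length of $P_n$ converges to that of $P$;
\item $\Phi_n \circ P_n$, suitably parametrized, is uniformly within $3\delta$ of $\Phi \circ P$;
\item if $P$ is a triangle, then $P_n$ can be cut into one triangle whose side lengths converge to those of $P$, and a fixed number of triangles with bounded side lengths $a,b,c$ such that $b - |a-c| \to 0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $V \subset P$ contain the vertices of $P$ and divide its sides into segments of length at most $\delta$.  Let $P_n$ be a polygon through the points $j_n v$, in order.  For each coordinate $f$ of $\Phi$, define
\[f_n(x) = \min_{v \in V} \big( f(v) + d(x, j_n v) \big).\]
Then $f_n$ is $1$-Lipschitz and $f_n(j_n v) \to f(v)$, which gives (1) and (2).  For (3), let $v_0, \dots, v_l$ be the points of $V$ along one side of $P$, and cut off the triangles with vertices $j_n v_0, j_n v_i, j_n v_{i+1}$.
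\end{proof}

\begin{corollary}\label{limit_corollary}
Let $P$ be a limit of the spaces $X_n$, and take $\kappa = 0$.
\begin{enumerate}
\item Suppose $P$ is a triangle, and triangles in $X_n$ of any given bounded perimeter satisfy \eqref{wedge} up to an error tending to $0$.  Then $P$ satisfies \eqref{wedge}.
\item If $\pa(c) \le \operatorname{length}(c)^2/4\pi$ for all polygons $c$ in all $X_n$, then the same holds for $P$.
\end{enumerate}
\end{corollary}
\begin{proof}
Apply \lemref{transfer_lemma} to a projection $\Phi$.  Each point of $\Int (\Phi \circ P)$ outside the closed $3\delta$-neighborhood of $\Phi(P)$ lies in $\Int (\Phi_n \circ P_n)$.  The measure of this neighborhood tends to $0$ with $\delta$.  So it suffices to bound $\liminf \pa(P_n)$, for each $\delta$, by the right side of the desired inequality for $P$.  This follows from parts (3) and (1) of the lemma, respectively.
\end{proof}

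\begin{lemma}\label{norm_lemma}
Let $N$ be a norm on $\R^2$, and let $\rho$ be $J(N)$ or $J^*(N)$.  Suppose every solid triangle $T$ with $N$-side lengths $a,b,c$ satisfies
\[\rho \, |T| \le \tfrac12 (a+b) \sqrt{b^2 - (a-c)^2}.\]
Then $N$ is Euclidean.
\end{lemma}
\begin{proof}
Let $B$ be the unit ball.  Let $x \in \partial B$ be a point where $N$ is differentiable, with derivative $\xi$; such points are dense in $\partial B$.  The triangle with vertices $0, x, x+tv$ has $a = 1$, $b = tN(v)$, and $c = 1 + t\xi(v) + o(t)$.  Letting $t \to 0^+$ gives
\begin{equation}\label{ellipse}
\xi(v)^2 + \rho^2 (x \wedge v)^2 \le N(v)^2 \qquad \text{for all } v.
\end{equation}
So $B$ lies in the ellipse $E_x$ on which the left side is at most $1$.  Since $\xi(x) = 1$, we have $|E_x| = \pi/\rho$.  If $\rho = J(N)$ then $|B| = |E_x|$, and we are done.

Suppose $\rho = J^*(N)$.  Pick $y \in \partial B$ with $\xi(y) = 0$, and a linear function $\eta$ with $|\eta| \le N$ and $\eta(y) = 1$.  Then
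\[1 = \xi(x)\eta(y) - \xi(y)\eta(x) \le \rho \, |x \wedge y|.\]
Now let $x' \in \partial B$ be any point of differentiability, and use the Euclidean structure with unit disk $E_{x'}$.  Its area form is $\rho$ times the standard one.  The vectors $x$ and $y$ have length at most $1$ and span a parallelogram of area at least $1$, so they are orthonormal.  In particular $x \in \partial E_{x'}$.  By density of the points $x$, we conclude $B = E_{x'}$.
\end{proof}

\begin{corollary}\label{et}
If $X$ satisfies the wedge inequality, then $X$ has property {\rm (ET)}.
\end{corollary}
\begin{proof}
Let $N$ be a metric differential.  The square of a degenerate seminorm on $\R^2$ is a quadratic form, so assume $N$ is a norm.  As $\tau(r) \le r/2$, all rescalings of $X$ satisfy \eqref{wedge} with $\kappa = 0$.  By \corref{limit_corollary}, so does the boundary of each solid triangle $T$ in $(\R^2, N)$.  Linear projections show that $\pa(\partial T) \ge J^*(N) |T|$.  Apply \lemref{norm_lemma}.
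\end{proof}

To treat Hausdorff area we need a theorem of Burago and Ivanov \cite{bi}: in a finite-dimensional normed space, a planar disk has least Hausdorff area among all Lipschitz chains with the same boundary, with coefficients in $\Z$, $\R$, or $\Z/2$.

\begin{corollary}\label{hausdorff}
If every triangle $\Delta$ in $X$ bounds a Lipschitz chain of Hausdorff area at most $|\overline\Delta|$, then $X$ has property {\rm (ET)}.
\end{corollary}
\begin{proof}
Let $N$ and $T$ be as above, and let $H = \frac12 (a+b) \sqrt{b^2 - (a-c)^2}$.  Given $\epsilon > 0$, choose a linear map $\Phi \colon \R^2 \to \ell^\infty_m$ with $(1-\epsilon) N \le \|\Phi\| \le N$, and apply \lemref{transfer_lemma} to $\partial T$.  By \lemref{wedge_lemma}, $P_n$ bounds a chain of Hausdorff area at most $H + o(1)$, and hence so does $\Phi_n \circ P_n$.  The linear homotopy from $\Phi_n \circ P_n$ to $\Phi \circ \partial T$ has area $O(\delta)$.  By the theorem of Burago and Ivanov, $\Phi(T)$ has Hausdorff area at most $H + o(1) + O(\delta)$.  Letting $n \to \infty$, then $\delta \to 0$, then $\epsilon \to 0$, we obtain $J(N) |T| \le H$.  Apply \lemref{norm_lemma}.
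\end{proof}

\section{Measuring fans}

Let $\gamma \colon [0,L] \to X$ be a geodesic, and let $p$ be a point not on $\gamma$.  Put
\[R(\theta) = d(p, \gamma(\theta)), \qquad \beta = \sqrt{1 - (R')^2}, \qquad \Omega = \setp{(r,\theta)}{0 \le \theta \le L, \ 0 \le r \le R(\theta)}.\]

\begin{definition}
A \defn{fan} from $p$ over $\gamma$ is a Lipschitz map $u \colon \Omega \to X$ such that each $u(\cdot, \theta)$ is a geodesic from $p$ to $\gamma(\theta)$.  Its \defn{width} is the function $G(r,\theta) = N_{(r,\theta)}(0,1)$, defined almost everywhere.
\end{definition}

We begin with a version of the Gauss lemma.

\begin{lemma}\label{gauss_lemma}
If $X$ has property {\rm (ET)}, then the metric differential of any fan satisfies $N(a,b)^2 = a^2 + G^2 b^2$ almost everywhere.
\end{lemma}
\begin{proof}
We have $N(1,0) = 1$, and $N(1,b) \ge 1$ for all $b$ because $d(p, u(r,\theta)) = r$.  So the quadratic form $N^2$ has no cross term.
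\end{proof}

For the rest of this section, $X$ satisfies the wedge inequality.  Let $u(r,\theta)$ be the point at distance $r$ from $p$ on the unique geodesic $[p, \gamma(\theta)]$.

\begin{lemma}\label{fan_lemma}
The map $u$ is a fan.  If $z$ and $z + (a,b)$ lie in a closed rectangle contained in the interior of $\Omega$, then
\[d(u(z), u(z + (a,b))) \le \sqrt{a^2 + 64 b^2}.\]
\end{lemma}
\begin{proof}
Let $r \le R(\theta), R(\theta')$.  By \thmref{strip_theorem}, $u(r,\theta')$ is within $4|\theta - \theta'|$ of some point $u(r',\theta)$.  Comparing distances to $p$ gives $|r - r'| \le 4|\theta - \theta'|$.  Thus $d(u(r,\theta), u(r,\theta')) \le 8|\theta - \theta'|$.  It follows that $u$ is Lipschitz and $G \le 8$.

By \corref{et} and \lemref{gauss_lemma}, $N(a,b)^2 \le a^2 + 64b^2$ almost everywhere.  By Fubini's theorem we may integrate this along almost every segment parallel to $(a,b)$.  The estimate follows by continuity.
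\end{proof}

We can now show that the fan is no wider than its model.

\begin{lemma}\label{width_lemma}
Almost everywhere on $\Omega$,
\begin{equation}\label{narrow}
G(r,\theta) \le \beta(\theta) \, \frac{\sn(r)}{\sn(R(\theta))}.
\end{equation}
\end{lemma}
\begin{proof}
Fix $\theta \in (0,L)$ such that $R'(\theta)$ exists and the conclusion of \lemref{gauss_lemma} holds at $(r,\theta)$ for all $r$ in a set $D \subset (0,R(\theta))$ of full measure.  Almost every $\theta$ has these properties.  Abbreviate $G(r) = G(r,\theta)$, $R_0 = R(\theta)$, and $\beta = \beta(\theta)$.

For small $\delta > 0$, put $\sigma = u(\cdot, \theta)$, $\alpha = u(\cdot, \theta + \delta)$, and $\varphi_\delta(r) = d(\alpha(r), \sigma)$.  Then $\varphi_\delta \le 4\delta$ by \thmref{strip_theorem}.  Let $r \in D$.  A point $\sigma(r')$ nearest to $\alpha(r)$ has $|r - r'| \le 4\delta$, so
\[\varphi_\delta(r) = \sqrt{(r-r')^2 + G(r)^2 \delta^2} + o(\delta) \ge G(r)\delta + o(\delta).\]
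Also $\varphi_\delta(r) \le d(\alpha(r), \sigma(r)) = G(r)\delta + o(\delta)$.  Hence $\varphi_\delta / \delta \to G$ boundedly on $D$.

We apply \lemref{strip_lemma} three times, each time dividing by $\delta$ and letting $\delta \to 0$.  First take $s < t$ in $D$, with $x = \sigma(s)$ and $y = \sigma(t)$.  This gives
\begin{equation}\label{middle}
\int_s^t G \le \tau(t-s) \big( G(s) + G(t) \big).
\end{equation}
Next take $s = 0$ and $x = p$, with $t \in D$ and $y = \sigma(t)$.  This gives
\begin{equation}\label{near}
\int_0^t G \le \tau(t) \, G(t).
\end{equation}
Finally take $s \in D$, $x = \sigma(s)$, $t = R(\theta + \delta)$, and $y = \gamma(\theta)$, so that $w' = \delta$.  We need to know $e$.  The triangle inequality at $p$ gives $d(x, \alpha(t)) \ge t - s$.  On the other hand, fix $t_0 \in (s, R_0)$.  By \lemref{fan_lemma}, $d(x, \alpha(t_0)) \le t_0 - s + O(\delta^2)$, and so $d(x, \alpha(t)) \le t - s + O(\delta^2)$.  As $d(x,y) = R_0 - s$, we find $e = R'(\theta)\delta + o(\delta)$.  Therefore
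\begin{equation}\label{far}
\int_s^{R_0} G \le \tau(R_0 - s) \big( G(s) + \beta \big).
\end{equation}

Inequality \eqref{middle} is linear in $G$ and translation invariant.  So it holds, for all $s < t$ in a slightly smaller interval, for any mollification $g$ of $G$ by a nonnegative kernel.  Expanding about the midpoint of $[s,t]$, with $\ell = t-s$, we get
\[\ell g + \frac{\ell^3}{24} g'' \le \Big( \frac{\ell}{2} - \frac{k^2 \ell^3}{24} \Big) \Big( 2g + \frac{\ell^2}{4} g'' \Big) + o(\ell^3),\]
that is, $g'' \ge k^2 g$.  Hence $G'' \ge k^2 G \ge 0$ as distributions.  After removing a null set from $D$, we may thus regard $G$ as a bounded convex function, and extend it continuously to $[0,R_0]$.

Dividing \eqref{near} by $t$ and letting $t \to 0$ gives $G(0) \le G(0)/2$, so $G(0) = 0$.  Similarly \eqref{far} gives $G(R_0) \le (G(R_0) + \beta)/2$, so $G(R_0) \le \beta$.  Now apply the maximum principle to $G - \beta \sn / \sn(R_0)$.
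\end{proof}

\section{Curvature}

It remains to turn the bound on width into a bound on curvature.  The next lemma does not assume the wedge inequality.

\begin{lemma}\label{variation_lemma}
Suppose $X$ has property {\rm (ET)}, and for every geodesic $\gamma$ and every $p \notin \gamma$ some fan from $p$ over $\gamma$ satisfies \eqref{narrow} almost everywhere.  Then $X$ is {\rm CAT($\kappa$)}.
\end{lemma}
\begin{proof}
Let $u$ be such a fan, and let $\eta \ge 0$ be smooth with compact support in $(0,L)$.  For small $\epsilon > 0$, the Lipschitz curve
\[c_\epsilon(\theta) = u(R(\theta) - \epsilon \eta(\theta), \theta)\]
joins the endpoints of $\gamma$, so it has length at least $L$.  We claim that for almost every $\epsilon$, its speed satisfies
\[|c_\epsilon'|^2 \le (R' - \epsilon \eta')^2 + \beta^2 \, \frac{\sn(R - \epsilon\eta)^2}{\sn(R)^2}\]
for almost every $\theta$.  Where $\eta > 0$, this follows from \lemref{gauss_lemma}, \eqref{narrow}, and Fubini's theorem.  Where $\eta = 0$ we have $\eta' = 0$, so $c_\epsilon$ agrees with $\gamma$ to first order and both sides equal $1$.

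Since $(R')^2 + \beta^2 = 1$ and $R$ is bounded away from $0$, it follows that
\[|c_\epsilon'| \le 1 - \epsilon \Big( R' \eta' + \beta^2 \eta \, \frac{\sn'(R)}{\sn(R)} \Big) + O(\epsilon^2),\]
uniformly in $\theta$.  Integrating and letting $\epsilon \to 0$, we obtain
\[\int_0^L \Big( R' \eta' + \beta^2 \eta \, \frac{\sn'(R)}{\sn(R)} \Big) \le 0.\]
By mollification this holds for all Lipschitz $\eta \ge 0$ with compact support.  Replacing $\eta$ by $\eta \sn(R)$, it becomes
\[\int_0^L \big( R' \sn(R) \, \eta' + \sn'(R) \, \eta \big) \le 0.\]
Put $F(\theta) = \int_0^{R(\theta)} \sn$.  Then $\sn'(R) = 1 + k^2 F$, so we have shown $F'' \ge 1 + k^2 F$ as distributions.

The corresponding function $\overline F$ on the comparison triangle for $p, \gamma(0), \gamma(L)$ satisfies $\overline F{}'' = 1 + k^2 \overline F$, and agrees with $F$ at $0$ and $L$.  By the maximum principle, $F \le \overline F$.  Thus the distance from $p$ to each point of $\gamma$ is at most the comparison distance.  The same is trivially true if $p \in \gamma$.  By \cite[Proposition II.1.7(2)]{bridson}, $X$ is CAT($\kappa$).
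\end{proof}

We can now prove Theorem \ref{main thmA}, with one more equivalent condition.

\begin{theorem}\label{main_theorem}
Let $X$ be a complete geodesic space and $\kappa \le 0$.  Fix coefficients $\Z$, $\R$, or $\Z/2$, and let area mean either Hausdorff area or mass.  The following are equivalent.
\begin{enumerate}
\item $X$ is {\rm CAT($\kappa$)}.
\item Every triangle $\Delta$ in $X$ bounds a Lipschitz $2$-chain of area at most $|\overline\Delta|$.
\item Every triangle $\Delta$ in $X$ satisfies $\pa(\Delta) \le |\overline\Delta|$.
\item $X$ satisfies the sharp cone inequality.
\end{enumerate}
\end{theorem}
\begin{proof}
Assume (1).  By Reshetnyak's majorization theorem \cite{reshetnyak}, the natural map from the boundary of the comparison triangle onto $\Delta$ extends to a $1$-Lipschitz map of the solid comparison triangle into $X$.  This gives (2) for either notion of area.

Assume (2).  If area means Hausdorff area, then $X$ has property (ET) by \corref{hausdorff}, so Hausdorff area equals mass.  In either case (3) follows from \lemref{mass_lemma}.

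By \lemref{wedge_lemma}, (3) implies the wedge inequality, which is equivalent to (4).

Finally, assume the wedge inequality.  Then $X$ has property (ET) by \corref{et}.  Lemmas \ref{fan_lemma} and \ref{width_lemma} provide the fans required in \lemref{variation_lemma}, and (1) follows.
\end{proof}

\begin{rem}
Completeness was used only in quoting Reshetnyak's theorem.  Each of (2), (3), and (4) implies (1) in any geodesic space.
\end{rem}

Projected area is well behaved under limits, so the theorem has a large-scale version.  For the Dehn function, the analogue of the ``if'' direction below is due to Wenger \cite{wenger19} and Stadler and Wenger \cite{sw}.  We allow asymptotic cones with arbitrary sequences of base points.

\begin{corollary}\label{asymptotic}
Let $X$ be a geodesic space and take $\kappa = 0$.  All asymptotic cones of $X$ are {\rm CAT(0)} if and only if
\[\pa(\Delta) \le |\overline\Delta| + o(\ell^2)\]
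for triangles $\Delta$ in $X$, uniformly as the perimeter $\ell$ tends to infinity.
\end{corollary}
\begin{proof}
Assume the inequality.  An asymptotic cone $Y$ is a complete geodesic space, and each of its triangles is a limit of spaces $(X, d/\lambda_n)$ with $\lambda_n \to \infty$.  Since always $\pa(\Delta) \le \ell^2$, triangles of bounded perimeter in these spaces satisfy \eqref{wedge} up to an error tending to $0$.  By \corref{limit_corollary}, $Y$ satisfies the wedge inequality, so $Y$ is CAT(0).

Conversely, suppose the inequality fails.  Then there are $\epsilon > 0$, rescalings $(X, d/\lambda_n)$ with $\lambda_n \to \infty$, triangles $\Delta_n$ of perimeter $1$ in them, and projections $\Phi_n$ vanishing at a vertex of $\Delta_n$, with $|\Int (\Phi_n \circ \Delta_n)| \ge |\overline{\Delta}_n| + \epsilon$.  Their ultralimits are a triangle $\Delta$ in an asymptotic cone and a projection $\Phi$ of that cone.  Along the ultrafilter, $\Phi_n \circ \Delta_n \to \Phi \circ \Delta$ uniformly.  So the interiors agree outside an arbitrarily small neighborhood of the null set $\Phi(\Delta)$, and $\pa(\Delta) \ge |\overline\Delta| + \epsilon$.  By \thmref{main_theorem}, this cone is not CAT(0).
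\end{proof}

We close with Theorem \ref{main thmB}.  A \defn{conical bicombing} \cite{dl} assigns to each pair $x,y \in X$ a constant-speed geodesic $\sigma_{xy} \colon [0,1] \to X$ from $x$ to $y$, in such a way that
\[d(\sigma_{xy}(t), \sigma_{x'y'}(t)) \le (1-t) \, d(x,x') + t \, d(y,y').\]
We will use Sas's theorem \cite{sas}: a plane convex body $K$ contains a quadrilateral of area at least $\frac{2}{\pi} |K|$, and one of strictly larger area unless $K$ is an ellipse.

\begin{theorem}\label{bicombing_theorem}
Let $X$ be a complete metric space with a conical bicombing.  The following are equivalent.
\begin{enumerate}
\item $X$ is {\rm CAT(0)}.
\item Every Lipschitz loop of length $\ell$ bounds a Lipschitz $2$-chain of mass at most $\ell^2/4\pi$.
\item Every polygon of length $\ell$ has projected area at most $\ell^2/4\pi$.
\item $X$ has property {\rm (ET)}.
\end{enumerate}
\end{theorem}
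\begin{proof}
Reshetnyak's theorem and the planar isoperimetric inequality show that (1) implies (2), and \lemref{mass_lemma} shows that (2) implies (3).

Assume (3), and let the norm $N$ be a metric differential.  By \corref{limit_corollary} and approximation by polygons, every convex body $K \subset \R^2$ satisfies
\[J^*(N) |K| \le \operatorname{length}_N(\partial K)^2 / 4\pi.\]
Let $K$ be the dual unit ball $B^*$ rotated by a right angle.  Then $\operatorname{length}_N(\partial K)$ is the integral over $\partial K$ of the support function of $K$ in the normal direction, which equals $2|K|$.  Hence $|B^*| \ge \pi J^*(N)$.  The diagonals of a quadrilateral in $B^*$ are vectors in $2B^*$, so its area is at most $2J^*(N) \le \frac{2}{\pi} |B^*|$.  By Sas's theorem $B^*$ is an ellipse, and (4) follows.

Assume (4).  Given a geodesic $\gamma$ and a point $p \notin \gamma$, define a fan by
\[u(r,\theta) = \sigma_{p, \gamma(\theta)} \big( r / R(\theta) \big).\]
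For fixed $\lambda \in (0,1)$, the curve $\theta \mapsto u(\lambda R(\theta), \theta)$ is $\lambda$-Lipschitz.  By \lemref{gauss_lemma}, at almost every point $(r,\theta)$ we therefore have $\lambda^2 (R')^2 + G^2 \le \lambda^2$, where $\lambda = r/R$.  That is, $G \le \beta r / R$, which is \eqref{narrow} for $\kappa = 0$.  By \lemref{variation_lemma}, $X$ is CAT(0).
\end{proof}

\end{document}
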